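\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\HQ}{\mathrm{H}\bbQ}
\newcommand{\id}{\mathrm{id}}
\newcommand{\too}{\longrightarrow}
\newcommand{\sq}[1]{\langle #1\rangle}
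\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\title[$\bbA^1$-invariance of motivic spectra with coefficients]{$\bbA^1$-homotopy invariance of motivic spectra with coefficients and the motivic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weibel, Thomason--Trobaugh and Tabuada showed that algebraic $K$-theory with $\bbZ/\ell^\nu$-coefficients is $\bbA^1$-homotopy invariant when $\ell$ is invertible. We prove the same for every motivic spectrum in the sense of Annala--Hoyois--Iwasa, over any base. Their theory therefore coincides with that of Morel--Voevodsky after completion at an invertible prime. The proof uses a version of the fundamental theorem and an action of those big Witt vectors which are algebraic power series. As an application, the motivic sphere and algebraic cobordism, constructed without $\bbA^1$-invariance, are $\bbA^1$-invariant over every regular noetherian scheme of characteristic zero. Over any regular noetherian scheme this holds after inverting the residue characteristics.
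\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $k$ be a commutative ring and $\ell$ a prime. The following theorem is due to Weibel \cite{Weibel} for rings, to Thomason--Trobaugh \cite{TT} for schemes, and to Tabuada \cite{Tabuada} in general.

\begin{theorem}\label{thm:known}
If $1/\ell\in k$, then $K(\cA;\bbZ/\ell^\nu)\to K(\cA[t];\bbZ/\ell^\nu)$ is an equivalence for every dg category $\cA$ over $k$.
\end{theorem}

The proof in \cite{Tabuada} has two ingredients. A fundamental theorem, extracted from the projective line, identifies $NK$ with a group of classes supported at infinity. The big Witt ring $W(k)=(1+zk[[z]],\times)$ then acts on this group, following Stienstra \cite{Stienstra}, and its unit $1-z$ has an $\ell$-th root. Sosnilo \cite{Sosnilo} extended the theorem to all finitary localizing invariants.

Many cohomology theories are not invariants of dg categories. Annala--Iwasa \cite{AI} and Annala--Hoyois--Iwasa \cite{AHI1,AHI2} constructed a category $\MS_S$ of \emph{motivic spectra} over a scheme $S$, in which $\bbA^1$-invariance is replaced by excision for smooth blow-ups; see \S\ref{sub:MS}. It contains algebraic $K$-theory, Hodge and crystalline cohomology, a sphere spectrum $\one$, and a cobordism spectrum $\MGL$. Its $\bbA^1$-invariant objects form the Morel--Voevodsky category $\SH(S)$. Two basic questions about the relation between these categories are:
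\begin{itemize}
\item[(A)] Does Theorem \ref{thm:known} hold for every motivic spectrum?
\item[(B)] Are $\one$ and $\MGL$, like $K$-theory, $\bbA^1$-invariant over a regular base?
\end{itemize}
To my knowledge both were open, even over the complex numbers. The closest result on (B) is due to Hoyois \cite{Hoyois}, who identified the positive part of the \emph{rational} sphere with a summand of rational $K$-theory. This article answers (A), and answers (B) away from the residue characteristics. In particular it settles (B) in characteristic zero.

\subsection*{Statement of results}
Let $S$ be a quasi-compact quasi-separated scheme. Write $N\in\MS_S$ for the reduced motive of $(\bbA^1,0)$, and $\sq{-1}\in\End(\one)$ for the degree of the map $y\mapsto -y$ of $\bbP^1$. A motivic spectrum $E$ is $\bbA^1$-invariant if and only if $\underline{\mathrm{Hom}}(N,E)=0$.

\begin{theorem}\label{thm:main}
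\begin{itemize}
\item[(i)] If the prime $\ell$ is invertible on $S$, then it acts invertibly on $N$. Hence $E/\ell^\nu$ is $\bbA^1$-invariant for every $E\in\MS_S$ and $\nu\geq1$.
\item[(ii)] Over any $S$, the element $4(\sq{-1}-1)$ acts as zero on $N$.
\end{itemize}
\end{theorem}

Let $\Lambda\subset\bbQ$ be obtained from $\bbZ$ by inverting the primes which are \emph{not} invertible on $S$. Thus $\Lambda=\bbZ$ when $S$ is a $\bbQ$-scheme. Let $L$ be the $\bbA^1$-localization functor, and let $\HQ$ be the summand of $\one\otimes\bbQ$ on which $\sq{-1}=1$.

\begin{theorem}\label{thm:sphere}
\begin{itemize}
\item[(i)] The following square in $\MS_S$ is cartesian:
$$\xymatrix@R=1.4em{\one\otimes\Lambda\ar[r]\ar[d]&L(\one\otimes\Lambda)\ar[d]\\ \HQ\ar[r]&L(\HQ).}$$
\item[(ii)] If $S$ is regular noetherian, then $\one\otimes\Lambda$ is $\bbA^1$-invariant. It therefore coincides with the Morel--Voevodsky sphere with $\Lambda$-coefficients.
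\end{itemize}
\end{theorem}

The proof of Theorem \ref{thm:main} follows the plan of \cite{Tabuada}, but Stienstra's action is not available. It is defined by infinite sums, which make sense because each nilpotent endomorphism is killed by almost all Frobenius operators. A general motivic spectrum has no such finiteness property. The way around this is that $(1-z)^{1/\ell}$ is an \emph{algebraic} power series, so it is a unit on a Nisnevich neighbourhood of $z=0$. We let such a unit act by a single residue at infinity. The fundamental theorem (Theorem \ref{thm:fundamental}) says that $1-z$ acts as the identity.

Several ideas come from elsewhere. Extracting $\ell$-th roots near the boundary of a curve is the mechanism of Suslin's rigidity theorem \cite{Suslin}. An analogue of Theorem \ref{thm:main}(i) for reciprocity sheaves over a field is due to Binda--Cao--Kai--Sugiyama \cite{BCKS}. The blow-up in Step II is the one used by Longke Tang to construct Gysin maps; see \cite{AHI2}. The relations in Proposition \ref{prop:relations} are among the Milnor--Witt relations established in $\MS_S$ by Hoyois \cite{Hoyois}. We prove directly the few facts of this kind that we need, so that no comparison of normalizations is required.

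\section{Applications}

\subsection*{Comparison with the Morel--Voevodsky category}
\begin{corollary}
\begin{itemize}
\item[(i)] If $\ell$ is invertible on $S$, then the inclusion $\SH(S)\subset\MS_S$ is an equivalence on the subcategories of $\ell$-complete objects.
\item[(ii)] Over any $S$, a motivic spectrum on which $2$ is invertible and $\sq{-1}=-1$ is $\bbA^1$-invariant.
\end{itemize}
\end{corollary}
\begin{proof}
In (i), $\underline{\mathrm{Hom}}(N,E)$ is $\ell$-complete and $\ell$ acts invertibly on it. In (ii), it is killed by $8$ and $2$ acts invertibly on it. In both cases it vanishes.
\end{proof}

\subsection*{Algebraic cobordism}
Call a motivic spectrum \emph{lisse} if it lies in the localizing subcategory generated by the dualizable objects. Motives of smooth projective $S$-schemes, and Thom spectra over them, are dualizable \cite{AHI2}. The spectrum $\MGL$ is a colimit of such Thom spectra over Grassmannians \cite{AHI1}, so it is lisse.

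\begin{corollary}\label{cor:lisse}
Let $S$ be regular noetherian. Then $E\otimes\Lambda$ is $\bbA^1$-invariant for every lisse $E$. In particular, $\MGL\otimes\Lambda$ coincides with Voevodsky's algebraic cobordism with $\Lambda$-coefficients.
\end{corollary}
\begin{proof}
For dualizable $E$ we have $\underline{\mathrm{Hom}}(N,E\otimes\Lambda)=E\otimes\underline{\mathrm{Hom}}(N,\one\otimes\Lambda)$, which vanishes by Theorem \ref{thm:sphere}. The $\bbA^1$-invariant objects are closed under colimits (\S\ref{sub:MS}). Finally, $L(\MGL)$ is Voevodsky's spectrum, being the same colimit of Thom spectra formed in $\SH(S)$.
\end{proof}

\subsection*{Motivic spectra over a field}
Write $T$ for the reduced motive of $\bbP^1$.

\begin{corollary}
Let $k$ be a field of characteristic zero.
\begin{itemize}
\item[(i)] An object of $\MS_k$ is $\bbA^1$-invariant if and only if it is lisse.
\item[(ii)] In $\MS_k$ we have $[\one,(\Sigma^{-1}T)^{\otimes n}]\simeq K^{MW}_n(k)$ for all $n\in\bbZ$. In particular $\End(\one)\simeq GW(k)$.
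\end{itemize}
Over a perfect field of characteristic $p$, item (ii) holds after inverting $p$.
\end{corollary}
\begin{proof}
Lisse objects are $\bbA^1$-invariant by Corollary \ref{cor:lisse}. Conversely, $\SH(k)$ is generated by the $T$-twists of the objects $LM(X)$ with $X$ smooth projective \cite{Riou}, and $LM(X)=M(X)$ is dualizable. By Theorem \ref{thm:sphere}, the groups in (ii) can be computed in $\SH(k)$, where they are given by Morel's theorem \cite{Morel}.
\end{proof}

\begin{remark}[Dg categories]
For a dg category $\cA$, the presheaf $X\mapsto K(\cA\otimes^{\mathbb L}\mathrm{perf}_{\mathrm{dg}}(X))$ satisfies Nisnevich descent, the blow-up formula and the projective bundle formula. It thus defines a motivic spectrum, and Theorem \ref{thm:main}(i) contains Theorem \ref{thm:known}.
\end{remark}

\begin{remark}[Sharpness]
The converse of Theorem \ref{thm:main}(i) holds. If $S$ has a residue field $\kappa$ of characteristic $\ell$, consider the motivic spectrum $X\mapsto K(X\times_S\Spec\kappa[\epsilon]/\epsilon^2)$. The unit $1+\epsilon t$ gives a class of order $\ell$ in its reduced cohomology of $\bbA^1$.

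The other half of the theorem of Weibel and Tabuada says that $K[1/p]$ is $\bbA^1$-invariant in characteristic $p$. This does not extend to all motivic spectra, as rational crystalline cohomology shows. I do not know whether the sphere is $\bbA^1$-invariant at $p$ over a regular scheme with a residue field of characteristic $p$. This part of (B) remains open.
\end{remark}

\section{Preliminaries}

\subsection{Motivic spectra}\label{sub:MS}
Let $\Sm_S$ be the category of smooth $S$-schemes of finite presentation. We use the Nisnevich-local category $\MS_S$ of \cite{AHI2}. It is a presentably symmetric monoidal stable $\infty$-category with a symmetric monoidal functor $M\colon\Sm_S\to\MS_S$. For $Y\to X$, write $M(X/Y)$ for the cofibre of $M(Y)\to M(X)$. Put
$$T:=M(\bbP^1/\infty),\qquad N:=M(\bbA^1/0).$$
We need the following facts from \cite[\S2 and \S4]{AHI1} and \cite{AHI2}.
\begin{itemize}
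\item[(M1)] $M(\emptyset)=0$, and $M$ sends Nisnevich squares to pushout squares.
\item[(M2)] $M$ sends the blow-up square of a closed immersion in $\Sm_S$ to a pushout square.
\item[(M3)] $T$ is $\otimes$-invertible. The objects $M(X)\otimes T^{\otimes i}$, $i\in\bbZ$, are compact generators.
\item[(M4)] ($\bbP^1$-homotopy invariance.) The map $e\colon\one\to T$ induced by $0\in\bbP^1$ is null-homotopic.
\item[(M5)] There are symmetric monoidal base change functors $E\mapsto E_X$ compatible with $M$. For $p\colon X\to S$ in $\Sm_S$, base change has a left adjoint $p_\sharp$, which satisfies the projection formula and sends the motive of $Y\in\Sm_X$ to $M(Y)$.
\end{itemize}
The $\bbA^1$-invariant objects form the right orthogonal of the compact objects $N\otimes M(X)\otimes T^{\otimes i}$. Hence they are closed under colimits, and $L\colon\MS_S\to\MS_S$ preserves colimits. The kernel of $L$ is the localizing subcategory generated by these compact objects.

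\subsection{Cohomology with supports}
For $E\in\MS_S$, $X\in\Sm_S$ and a finitely presented closed subscheme $Z\subset X$, put
$$E^n(X):=[M(X),\Sigma^nE]=[\one_X,\Sigma^nE_X],\qquad E^n_Z(X):=[M(X/(X-Z)),\Sigma^nE].$$
These groups fit into a long exact sequence with boundary $\partial\colon E^{n-1}(X-Z)\to E^n_Z(X)$. There are cup products, and $\partial(\alpha\beta)=\alpha\,\partial\beta$ when $\alpha$ is a class of degree zero defined on all of $X$. The ring
$$A(X):=\one^0(X)=\End(\one_X)=\End(T_X)$$
is commutative and acts on all these groups.

A \emph{Nisnevich neighbourhood} of $Z$ is an \'etale map $U\to X$ in $\Sm_S$ which is an isomorphism over $Z$. By (M1) we have $E^n_Z(X)\simeq E^n_Z(U)$. Also, cohomology with supports in a disjoint union is the direct sum of the cohomologies with supports in the pieces.

\subsection{Degrees and residues}\label{sub:res}
The fibre of $M(\bbP^1)\to\one$ maps by an equivalence to $T$. This gives a map $T\to M(\bbP^1)$. For $Y\in\Sm_S$, restriction along it defines
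$$\deg\colon(E\otimes T)^0(\bbP^1_Y)\too[M(Y)\otimes T,E\otimes T]=E^0(Y).$$
For $\alpha\in E^0(Y)$ and $\xi\in T^0(\bbP^1_Y)$ we have $\deg(\alpha\xi)=\alpha\deg\xi$. The degree of a class with supports is defined by forgetting the supports.

A $Y$-morphism $\varphi\colon\bbP^1_Y\to\bbP^1_Y$ induces an endomorphism $\deg\varphi\in A(Y)$ of the fibre $T_Y$. It is multiplicative in $\varphi$, and $\deg(\varphi^*\xi)=\deg\varphi\cdot\deg\xi$.

Let $D\subset\bbP^1_Y$ be a section, $U$ a Nisnevich neighbourhood of $D$, and $\beta\in(E\otimes T)^{-1}(U-D)$. Using excision, define
$$\Res_D\beta:=\deg(\partial\beta)\in E^0(Y).$$
This does not change when $U$ is replaced by a smaller Nisnevich neighbourhood. If $\beta$ is defined on the complement in $\bbP^1_Y$ of finitely many disjoint sections, then \emph{the sum of its residues is zero}, by exactness of the long exact sequence.

\section{Proof of Theorem \ref{thm:main}}

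\subsection*{Step I - Symbols}
Let $X\in\Sm_S$ and $u\in\cO(X)^\times$. The automorphism $\mu_u\colon y\mapsto uy$ of $\bbP^1_X$ fixes the sections $0$ and $\infty$. Put $\sq u:=\deg\mu_u\in A(X)$, so that $\sq{uv}=\sq u\sq v$.

The group $\cO(X)^\times$ acts on $T_X$ under $e\colon\one_X\to T_X$. It therefore acts on the set of homotopy classes of null-homotopies of $e$. By (M4) this set is a torsor under $\pi_1\Map(\one_X,T_X)=T^{-1}(X)$. Given a null-homotopy $H$ of $e$ over $S$, define
$$[u]_H:=\mu_u(H)-H\in T^{-1}(X).$$
This class is compatible with pullback in $X$. From $\mu_u\mu_vH-H=(\mu_uH-H)+\mu_u(\mu_vH-H)$ we get
\begin{equation}\label{eq:cocycleH}
[uv]_H=[u]_H+\sq u[v]_H.
\end{equation}

\subsection*{Step II - Thom classes}
Let $i\colon Z\to X$ be an effective Cartier divisor, with $Z$ and $X$ in $\Sm_S$, and put $X^\circ:=X-Z$. Let $B$ be the blow-up of $X\times\bbP^1$ along $Z\times\infty$, with exceptional divisor $B_Z$. Let $B_0\simeq X$ and $B_\infty\simeq X$ be the strict transforms of $X\times0$ and $X\times\infty$. The intersection $B_\infty\cap B_Z$ is a section of $B_Z\to Z$. By (M2), the blow-down gives a cofibre sequence
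\begin{equation}\label{eq:blowup}
M(B_Z/Z)\stackrel{\iota}{\too}M(B/B_\infty)\stackrel{\pi}{\too}M(X)\otimes T.
\end{equation}
The section $B_0$ gives a map $\sigma\colon M(X)\to M(B/B_\infty)$ with $\pi\sigma=\id\otimes e$. The null-homotopy $\id\otimes H$ therefore determines a lift of $\sigma$ to $M(B_Z/Z)$. The construction is natural for open subschemes of $X$, and the first term of \eqref{eq:blowup} vanishes for $X^\circ$. So the lift refines to a map
$$\kappa_H\colon M(X/X^\circ)\too M(B_Z/Z).$$

Suppose now that $Z$ is defined by a function $f$. Then $B\subset X\times\bbP^1\times\bbP^1$ is given by the equation $y'=fy$, that is, $y'_0y_1=fy_0y'_1$ where $y=y_0/y_1$ and $y'=y'_0/y'_1$. We have
$$B_0=\{y=y'=0\},\qquad B_\infty=\{y=y'=\infty\},\qquad B_Z=\{f=0,\ y=\infty\}.$$
The coordinate $y'$ identifies $M(B_Z/Z)$ with $M(Z)\otimes T$. It also defines a second map $\pi'\colon M(B/B_\infty)\to M(X)\otimes T$, with
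$$\pi'\iota=i\otimes\id,\qquad\pi'\sigma=\id\otimes e.$$

\begin{lemma}\label{lem:linear}
For $\alpha\in E^0(X)$ we have
$$\alpha\cdot\partial[f]_H=\pm(\alpha|_Z\otimes\id_T)\circ\kappa_H\quad\text{in }(E\otimes T)^0_Z(X),$$
where the sign is universal. In particular, $\alpha\cdot\partial[f]_H=0$ if $\alpha|_Z=0$.
\end{lemma}
\begin{proof}
Let $p\colon X^\circ\to S$ be the structure map and $j\colon X^\circ\to X$ the inclusion. The class
$$\omega:=p_\sharp[f]_H\in\pi_1\Map(M(X^\circ),M(X^\circ)\otimes T)$$
is the difference of the null-homotopies $\mu_f(\id\otimes H)$ and $\id\otimes H$ of $\id\otimes e$. By adjunction, $\alpha|_{X^\circ}\cdot[f]_H=(\alpha|_{X^\circ}\otimes\id)\circ\omega$.

A map out of $M(X/X^\circ)$ consists of a map out of $M(X)$ and a null-homotopy of its restriction to $M(X^\circ)$. Consider
$$(i\otimes\id)\kappa_H=\pi'\iota\kappa_H\colon M(X/X^\circ)\too M(X)\otimes T.$$
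Its underlying map on $M(X)$ is $\pi'\sigma=\id\otimes e$. Over $X^\circ$ the map $\pi$ is an equivalence, and the given null-homotopy of $\sigma$ is $\pi^{-1}(\id\otimes H)$. Since $\pi'\pi^{-1}=\mu_f$ over $X^\circ$, the given null-homotopy of $\pi'\sigma$ is $\mu_f(\id\otimes H)$.

On the other hand, $\id\otimes H$ is a null-homotopy of the underlying map on all of $M(X)$. Hence $(i\otimes\id)\kappa_H$ is, up to sign, the boundary of the difference of these two null-homotopies. That is, it equals $\pm\partial((j\otimes\id)\omega)$. Now compose with $\alpha\otimes\id$.
\end{proof}

Let $w$ be the coordinate on $\bbA^1$. The class $\partial[w]_H\in T^0_0(\bbA^1)=T^0_0(\bbP^1)$ has a degree in $A(S)$. This degree depends on $H$, and we do not claim that it is a unit. The following is enough.

\begin{lemma}\label{lem:unit}
The elements $\deg\partial[w]_H$, as $H$ varies, generate the unit ideal of $A(S)$.
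\end{lemma}
\begin{proof}
Apply the construction above to $X=\bbP^1$, with coordinate $w$, and $Z=\{0\}$. Identify $M(B_Z/Z)$ with $T$ through $y'=wy$. By excision and Lemma \ref{lem:linear} with $\alpha=1$, we have $\kappa_H=\pm\partial[w]_H$.

Divide \eqref{eq:blowup} and $\sigma$ by their restrictions over $\infty\in X$. We obtain a cofibre sequence
$$T\stackrel{\iota}{\too}C\stackrel{\pi}{\too}T\otimes T$$
and a map $\sigma\colon T\to C$ with $\pi\sigma=\id_T\otimes e$. The lift of $\sigma$ determined by $\id_T\otimes H$ is $\pm\deg\partial[w]_H$. Since $T$ is invertible, every null-homotopy of $\id_T\otimes e$ has the form $\id_T\otimes H$. Up to sign, the elements in the statement therefore form the nonempty set
$$\Omega:=\{\lambda\in\End(T)\ :\ \iota\lambda=\sigma\text{ in }[T,C]\}.$$

Here $C$ is the quotient of $M(B)$ by the two curves $B_\infty$ and $F:=\{w=\infty\}$, glued at their common point. Let $\widetilde{\bbP}^2$ be the blow-up of the origin in the projective plane with affine coordinates $(w,y')$. These coordinates define a map $B\to\widetilde{\bbP}^2$, which is the blow-up of the point $[w:y':1]=[0:1:0]$, with exceptional curve $B_\infty$. Indeed, $B$ is the toric surface whose divisors $B_0$, $\{w=0\}$, $B_Z$, $B_\infty$, $F$ have rays
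$$(0,1),\quad(1,0),\quad(1,-1),\quad(0,-1),\quad(-1,0),$$
and removing $(0,-1)=(1,-1)+(-1,0)$ leaves the fan of $\widetilde{\bbP}^2$. The curve $F$ maps isomorphically onto the line at infinity. By (M2) we get $C\simeq M(\widetilde{\bbP}^2/F)$. Under this equivalence $\sigma$ and $\iota$ are the strict transforms of the two coordinate axes, parametrized by $w$ and by $y'$.

Exchanging $w$ and $y'$ thus gives an automorphism of $C$ which exchanges $\sigma$ and $\iota$. If $\lambda\in\Omega$, it follows that $\sigma\lambda=\iota$, and so $\iota\lambda^2=\iota$. Hence $\lambda':=\lambda^2+\lambda-1$ also lies in $\Omega$, and $(\lambda+1)\lambda-\lambda'=1$.
\end{proof}

\begin{definition}
Fix finitely many $H_r$ and $a_r\in A(S)$ with $\sum_ra_r\deg\partial[w]_{H_r}=1$. For a unit $u$ put $[u]:=\sum_ra_r[u]_{H_r}$. For an equation $f$ of a smooth divisor $Z\subset X$ put $\tau(f):=\partial[f]\in T^0_Z(X)$.
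\end{definition}

By construction, \eqref{eq:cocycleH} and Lemma \ref{lem:linear}, we have
\begin{gather}
[uv]=[u]+\sq u[v],\label{eq:cocycle}\\
\alpha\cdot\tau(f)=0\quad\text{if }\alpha\in E^0(X)\text{ and }\alpha|_Z=0,\label{eq:linear}\\
\deg\tau(y)=1\quad\text{for the standard coordinate }y\text{ on }\bbP^1.\label{eq:normal}
\end{gather}
Let $D\subset\bbP^1_Y$ be a section, $f$ an equation of $D$ on an open neighbourhood, and $u$ a unit on that neighbourhood. Since $\partial[u]=0$, formula \eqref{eq:cocycle} gives $\tau(uf)=\sq u\tau(f)$. Applying \eqref{eq:linear} to $\sq u-\sq{u|_D}$, where $u|_D$ is regarded as a unit on $Y$, we obtain
\begin{equation}\label{eq:change}
\tau(uf)=\sq{u|_D}\,\tau(f).
\end{equation}

\subsection*{Step III - Relations between degrees}
\begin{proposition}\label{prop:relations}
Let $Y\in\Sm_S$.
\begin{itemize}
\item[(a)] We have $\deg\tau(y-c)=\deg\tau(-1/y)=1$ for $c\in\cO(Y)$, and $\sq{u^2}=1$ for $u\in\cO(Y)^\times$.
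\item[(b)] If $a$, $b$ and $a+b$ are units on $Y$, then $\sq a+\sq b=\sq{a+b}+\sq{ab(a+b)}$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) For $\varphi(y)=y/(1+cy)$, formula \eqref{eq:change} gives $\varphi^*\tau(y)=\tau(y)$. So $\deg\varphi=1$ by \eqref{eq:normal}. Conjugating by $y\mapsto1/y$, we see that translations have degree one as well. Hence so does every automorphism of $\bbP^1_Y$ given by a product of elementary matrices. This applies to $y\mapsto y-c$, to $y\mapsto-1/y$, and to $y\mapsto u^2y$, which is given by $\mathrm{diag}(u,u^{-1})$.

(b) After dividing by $a+b$, we may assume that $b=1-a$. The function
$$\varphi(y)=\frac{y-a}{y(y-1)}$$
defines an endomorphism of $\bbP^1_Y$, with simple zeros at $a,\infty$ and simple poles at $0,1$. These four sections are disjoint. We compute $\deg\varphi$ twice, using (a) and \eqref{eq:change}.

The class $\varphi^*\tau(y)=\tau(\varphi)$ is the sum of a class supported at $a$ and a class supported at $\infty$. The ratio of $\varphi$ to $y-a$ has value $-1/ab$ at $a$, and its ratio to $-1/y$ has value $-1$ at $\infty$. Thus $\deg\varphi=\sq{-ab}+\sq{-1}$.

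The class $\varphi^*\tau(-1/y)=\tau(-1/\varphi)$ is supported at $0$ and $1$. The ratio of $-1/\varphi$ to $y$ has value $-1/a$ at $0$, and its ratio to $y-1$ has value $-1/b$ at $1$. Thus $\deg\varphi=\sq{-a}+\sq{-b}$. Equate the two results and multiply by $\sq{-1}$.
\end{proof}

\begin{lemma}\label{lem:inj}
For every quasi-compact open $U\subset\bbA^1$ containing the zero section, the restriction $A(U)\to A(U-0)$ is injective.
\end{lemma}
\begin{proof}
An element of the kernel comes from a class with supports in $0$. By excision it extends to a class on $\bbP^1$ which vanishes at $\infty$, and so it factors through $M(\bbA^1)\to M(\bbP^1)\to T$. It suffices to see that this composite is null. It is adjoint to the map $\one_{\bbA^1}\to T_{\bbA^1}$ given by the tautological section. That section is the zero section followed by a translation, and translations fix $\infty$. So the map factors through $e$, which is null by (M4).
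\end{proof}

\begin{lemma}\label{lem:AS}
There is a Nisnevich neighbourhood $V_0$ of $z=0$ in $\bbA^1$ on which $1-z$ is a unit and $4(\sq{1-z}-1)=0$.
\end{lemma}
\begin{proof}
Put $c:=1-x+x^2$. Let $V_0\subset\bbA^1$ be the open set where $(1-x)(1-2x)c$ is invertible, and map it to $\bbA^1$ by $z=x(1-x)$. This map is \'etale, the preimage of $z=0$ is $x=0$, and $1-z=c$.

Put $d:=\sq c-1$. By Lemma \ref{lem:inj} it is enough to prove $4d=0$ on $V_0-0$, where $x$ is also a unit. Apply Proposition \ref{prop:relations} to the three sums
$$(1-x)+x^2=c,\qquad x+(1-x)^2=c,\qquad x+(1-x)=1.$$
We obtain
$$d\,(1+\sq{1-x})=0,\qquad d\,(1+\sq x)=0,\qquad(1-\sq x)(1-\sq{1-x})=0.$$
Multiplying the third relation by $d$ and using the first two gives $4d=0$.
\end{proof}

\subsection*{Step IV - Algebraic Witt vectors and the fundamental theorem}
Let $Y:=\bbA^1$, with coordinate $s$, and let $w$ be the coordinate on $\bbP^1_Y$. Write $D_0$, $D_s$ and $D_\infty$ for the sections $w=0$, $w=s$ and $w=\infty$. A class $\alpha\in E^0(\bbA^1)$ pulls back along $w$ to a class $\alpha(w)$ on $\bbP^1_Y-D_\infty$.

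The function $z=s/w$ is regular on $\bbP^1_Y-D_0$ and vanishes on $D_\infty$. A Nisnevich neighbourhood $V$ of $z=0$ in $\bbA^1$ therefore pulls back to a Nisnevich neighbourhood $U$ of $D_\infty$. The function $w$ is a unit on $U-D_\infty$. For $\xi\in T^{-1}(V)$ define
\begin{equation}\label{eq:action}
\xi\odot\alpha:=-\Res_{D_\infty}\big(\sq w\cdot\alpha(w)\cdot\xi(s/w)\big)\in E^0(Y)=E^0(\bbA^1).
\end{equation}
This is $A(S)$-linear in $\xi$, and it does not change when $\xi$ is restricted to a smaller Nisnevich neighbourhood.

A unit $h$ on $V$ with $h(0)=1$ is a big Witt vector whose power series is algebraic. The operator $[h]\odot-$ is our substitute for its action on $NK$.

\begin{theorem}[Fundamental theorem]\label{thm:fundamental}
For all $E\in\MS_S$ and $\alpha\in E^0(\bbA^1)$ we have $[1-z]\odot\alpha=\alpha-\alpha(0)$.
\end{theorem}
\begin{proof}
Let $c\in\{0,s\}$. The class $\beta_c:=\alpha(w)\cdot[w-c]$ is defined on the complement of the disjoint sections $D_c$ and $D_\infty$. Apply \eqref{eq:linear} on $\bbP^1_Y-D_\infty$ to $\alpha(w)-\alpha(c)$. It shows that the boundary of $\beta_c$ along $D_c$ is
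$$\alpha(w)\cdot\tau(w-c)=\alpha(c)\cdot\tau(w-c).$$
By Proposition \ref{prop:relations}(a), $\Res_{D_c}\beta_c=\alpha(c)$. Since the residues sum to zero,
$$\Res_{D_\infty}\beta_c=-\alpha(c).$$

The open set $\bbP^1_Y-(D_0\cup D_s)$ is a neighbourhood of $D_\infty$. On the complement of $D_\infty$ in it, formula \eqref{eq:cocycle} gives $[w-s]=[w]+\sq w[1-s/w]$. Hence
$$\beta_s-\beta_0=\sq w\cdot\alpha(w)\cdot[1-s/w].$$
Taking residues along $D_\infty$ proves the theorem.
\end{proof}

We apply this to $E=N$ and the quotient map $q\colon M(\bbA^1)\to N$. Since $q(0)=0$,
\begin{equation}\label{eq:universal}
[1-z]\odot q=q\quad\text{in }[M(\bbA^1),N].
\end{equation}
The map $q$ is a split epimorphism, because $M(\bbA^1)\simeq\one\oplus N$.

\subsection*{Proof of item (i)}
Let $n$ be a positive integer invertible on $S$. Let $V_n\subset\mathbb G_m$ be the open set, with coordinate $g$, on which $1+g+\dots+g^{n-1}$ is invertible. The map $z=1-g^n$ is \'etale, and the preimage of $z=0$ is the section $g=1$. So $V_n$ is a Nisnevich neighbourhood of $z=0$ on which $1-z=g^n$.

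Suppose that $\ell=2$. On $V_4$, formula \eqref{eq:cocycle} and Proposition \ref{prop:relations}(a) give
$$[1-z]=(1+\sq{g^2})[g^2]=2[g^2].$$
By \eqref{eq:universal}, $q$ is divisible by $2$.

Suppose that $\ell$ is odd, and work on $V_\ell\times_{\bbA^1}V_0$. There $\sq g=\sq{g^\ell}=\sq{1-z}$, so $4\sq g=4$ by Lemma \ref{lem:AS}. Formula \eqref{eq:cocycle} gives
$$4[1-z]=4(1+\sq g+\dots+\sq g^{\ell-1})[g]=4\ell[g].$$
By \eqref{eq:universal}, $4q$ is divisible by $\ell$, and hence so is $q$.

In both cases, composing with a section of $q$ shows that $\id_N=\ell\beta$ for some $\beta\in\End(N)$. Thus $\ell$ acts invertibly on $N$. It then acts invertibly on $\underline{\mathrm{Hom}}(N,E)$ for every $E$, and so $\underline{\mathrm{Hom}}(N,E/\ell^\nu)=0$. \qed

\subsection*{Proof of item (ii)}
For a unit $u$, expand $[-u]$ in two ways with \eqref{eq:cocycle}. This gives
$$(\sq{-1}-1)[u]=(\sq u-1)[-1].$$
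Take $u=1-z$ on $V_0$. By Lemma \ref{lem:AS} we get $4(\sq{-1}-1)[1-z]=0$. By \eqref{eq:universal}, $4(\sq{-1}-1)q=0$. Since $q$ is a split epimorphism, $4(\sq{-1}-1)$ acts as zero on $N$. \qed

\section{Proof of Theorem \ref{thm:sphere}}

Let $\Phi(E)$ be the fibre of $E\to L(E)$. By \S\ref{sub:MS}, the functor $\Phi$ preserves colimits, and its values lie in the localizing subcategory generated by the objects $N\otimes M(X)\otimes T^{\otimes i}$. Consider the following two properties of an object $F\in\MS_S$:
\begin{itemize}
\item[(1)] every prime which is invertible on $S$ acts invertibly on $F$;
\item[(2)] the summand of $F\otimes\bbQ$ on which $\sq{-1}=-1$ is zero.
\end{itemize}
Each property defines a localizing subcategory. By Theorem \ref{thm:main}, both contain the objects $N\otimes M(X)\otimes T^{\otimes i}$. Hence $\Phi(\one)$ has both properties.

By (1) and the definition of $\Lambda$, every prime acts invertibly on $\Phi(\one\otimes\Lambda)=\Phi(\one)\otimes\Lambda$. So the map $\Phi(\one\otimes\Lambda)\to\Phi(\one\otimes\bbQ)$ is an equivalence. By (2), so is the map $\Phi(\one\otimes\bbQ)\to\Phi(\HQ)$. The composite is the map between the horizontal fibres of the square in item (i), which is therefore cartesian.

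For item (ii) we use the theorem of Hoyois \cite{Hoyois} that $\HQ$ represents the eigenspaces of the Adams operations on rational algebraic $K$-theory. In particular, $\HQ$ is a direct summand of $\KGL\otimes\bbQ$, where $\KGL\in\MS_S$ is the $T$-periodic spectrum representing algebraic $K$-theory. If $S$ is regular noetherian, then so is every $X\in\Sm_S$, and $K(X)\to K(X\times\bbA^1)$ is an equivalence by Quillen's theorem \cite{Quillen}. Hence $\KGL\otimes\bbQ$ and its summand $\HQ$ are $\bbA^1$-invariant. By item (i), so is $\one\otimes\Lambda$. It thus coincides with $L(\one)\otimes\Lambda$, and $L(\one)$ is the unit of $\SH(S)$. \qed

\end{document}
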